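# Straight-line bases of Hecke algebras: a short proof of the BMR freeness theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hecke algebra of a finite complex reflection group $W$ is free of rank $|W|$, with a basis given by the straight segments from the points of a regular orbit to a generic point. The proof uses no classification, no presentation of the braid group and no computer. It contains the theorem of Marin and Pfeiffer on 2-reflection groups, over $\mathbb Z[q,q^{-1}]$, and it also gives freeness over every parabolic subalgebra.

## 1. Introduction

### Definitions and statement

Let $W\subset GL(V)$ be a finite complex reflection group, and fix a $W$-invariant Hermitian norm on $V$. We call the reflecting hyperplanes *mirrors* and write $X$ for the complement of their union. By Steinberg's theorem [St], $W$ acts freely on $X$. Write $\bar y$ for the image of $y\in X$ in $X/W$.

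Fix $x\in X$. The braid group is $B=\pi_1(X/W,\bar x)$, with paths composed from left to right. A loop at $\bar x$ lifts to a path from $x$ to some $wx$, and this defines a homomorphism $B\to W$.

Given a mirror $H$, let $r_\theta$ be the linear map that fixes $H$ pointwise and multiplies $H^\perp$ by $e^{i\theta}$. The pointwise stabiliser of $H$ in $W$ is cyclic of some order $n=n_H$, and is generated by $s=s_H=r_{2\pi/n}$. Suppose that $z\in X$ lies in an open ball which is centred on $H$ and meets no other mirror. The arc $r_\theta z$, $0\le\theta\le 2\pi/n$, projects to a loop $\tau_z$ in $X/W$. The *braided reflections* about $H$ are the elements $\gamma\tau_z\gamma^{-1}\in B$, where $\gamma$ is a path from $\bar x$ to $\bar z$ (see [BMR, §2]).

Let $R$ be a commutative ring. For each mirror choose a monic polynomial $P_H\in R[u]$ of degree $n_H$ with invertible constant term, such that $P_{wH}=P_H$ for all $w\in W$. The *Hecke algebra* is
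$$\mathcal H=RB\,\big/\,\big(P_H(\sigma): H\text{ a mirror},\ \sigma\text{ a braided reflection about }H\big).$$

Put $O=Wx$. A *wall* is a real hyperplane of the form $H+\mathbb Ra$, with $H$ a mirror and $a\in O$. A point is *generic* if it lies on no wall. Generic points are dense in $V$ and lie in $X$. For $a\in O$,
$$\text{if the segment }[a,y]\text{ meets }H,\text{ then }y\in H+\mathbb Ra. \tag{1}$$
So if $y$ is generic, all the segments $[a,y]$ with $a\in O$ lie in $X$, and so do their $W$-translates.

**Theorem.** *Let $y$ be generic. For $w\in W$, let $T_w\in B$ be the image of the broken line $x\to wy\to wx$. Then $(T_w)_{w\in W}$ is an $R$-basis of $\mathcal H$. In particular, $\mathcal H$ is free of rank $|W|$.*

If all reflections have order 2, we may take $R=\mathbb Z[q,q^{-1}]$ and $P_H=(u+1)(u-q)$. For the groups $G_{12}$, $G_{22}$, $G_{24}$, $G_{27}$, $G_{29}$, $G_{31}$, $G_{33}$ and $G_{34}$ this gives the main theorem of Marin and Pfeiffer [MP].

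### Previous work

Broué, Malle and Rouquier [BMR] conjectured freeness, and showed that it suffices to span $\mathcal H$ by $|W|$ elements. The conjecture is classical for Coxeter groups. The other groups were treated case by case: the infinite series by Ariki–Koike, Broué–Malle and Ariki, and the exceptional groups by Broué–Malle, Funar, Marin, Marin–Pfeiffer, Chavli and Tsuchioka. See [CCPP, §2.2] for the history and references.

The proof in [MP] uses presentations of the braid groups due to Bannai, Bessis–Michel and Bessis, and solutions of their word problems. It then completes a coset table for each group by computer; for $G_{34}$ this took three weeks. The most recent proof, by Chavli, Chlouveraki, Pfeiffer and Psaromiligkos [CCPP], applies one construction and one verification procedure to all exceptional groups. That verification is again a computer calculation for each group.

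The strongest classification-free result I know is due to Losev [Lo]: every specialisation of $\mathcal H$ over $\mathbb C$ has a largest finite-dimensional quotient, of dimension $|W|$. This does not show that $\mathcal H$ is finitely generated. Etingof's deduction of freeness in characteristic zero [Et] uses [MP].

### What is new

The new contribution is the basis $(T_w)$ and the direct proof in Section 2 that it spans. This replaces all the case analysis and computation.

The idea is to move $y$ and follow the segments $[a,y]$. When one of them sweeps across a mirror, its class is multiplied by a unit, up to a combination of *shorter* segments. We prove this by induction on the number of points of $O$ that are closer to $y$ than $a$ is. Hence the span of the segments does not change as $y$ moves, and so it contains every path.

Linear independence follows from the monodromy argument of [BMR, §4], which is not new and is given in full in Section 3. Apart from Steinberg's theorem, we use only elementary topology and the local theory of linear differential equations. Section 4, which is not needed for the Theorem, deduces the parabolic freeness conjecture.

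Some ingredients have classical sources. The sets $U_J$ below are higher-order Voronoi cells [SH]. Lemma 1(iii) is the familiar monotonicity of Brillouin zones along rays (compare [Bi]). Triangular wall-crossing is the pattern of Picard–Lefschetz theory and of Stokes filtrations. No result from these subjects is used.

## 2. The segments span

### Paths modulo the Hecke relations

For $y\in X$, let $\Omega_y$ be the set of homotopy classes of paths in $X/W$ from $\bar x$ to $\bar y$. Put
$$L_y=\mathcal H\otimes_{RB}R[\Omega_y].$$
Then $L_x=\mathcal H$ and $L_{wy}=L_y$. Appending the image of a path in $X$ from $y$ to $z$ gives an isomorphism of left $\mathcal H$-modules $L_y\to L_z$, called *transport*. It depends only on the homotopy class of the path, so $L$ is a local system on $X$.

A section of $L$ over a set, or along a path, is *flat* if transport within that set, or along that path, preserves it. A *subsystem* over an open set $U\subset X$ is a family of $R$-submodules $M_y\subset L_y$, $y\in U$, preserved by transport along paths in $U$.

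If $a\in O$ and $[a,y]\subset X$, write $\langle a,y\rangle\in L_y$ for the class of this segment. The section $\langle a,\cdot\rangle$ is flat on the open set where it is defined, because moving the endpoint gives a homotopy. We also have
$$\langle wa,wy\rangle=\langle a,y\rangle,\qquad\qquad \xi\,P_H(\tau_z)=0\quad\text{for all }\xi\in L_z. \tag{2}$$
The second identity holds because $\gamma\,P_H(\tau_z)=P_H(\gamma\tau_z\gamma^{-1})\,\gamma$ for $\gamma\in\Omega_z$.

### Distances

For $a\in O$, $y\in V$ and $J\subset O$, put
$$N(a,y)=\{b\in O:\ |y-b|<|y-a|\},$$
$$U_J=\{y\in V:\ |y-b|<|y-c|\ \text{ for all }b\in J,\ c\in O\setminus J\}.$$
Each $U_J$ is open, and $U_O=V$.

**Lemma 1.**

(i) *$y\in U_{N(a,y)}$.*

(ii) *If $a\in J$ and $y\in U_J$, then $N(a,y)\subset J\setminus\{a\}$.*

(iii) *If $z\in[a,y]$, then $N(a,z)\subset N(a,y)$.*

*Proof.* Parts (i) and (ii) are immediate from the definitions. For (iii), let $b\in N(a,z)$. Then
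$$|y-b|\le|y-z|+|z-b|<|y-z|+|z-a|=|y-a|.\qquad\square$$

### Passing on either side of a mirror

Let $a\in O$ and $y\in X$. Suppose that $[a,y]$ meets a mirror $H$, at the point $p$, and meets no other mirror. Let $\alpha$ be the complex linear form with kernel $H$ and $\alpha(a)=1$. A segment $[a,v]$ meets $H$ exactly when $\alpha(v)\in\mathbb R_{\le0}$. The wall $H+\mathbb Ra$ is $\{\operatorname{Im}\alpha=0\}$.

Choose a convex open neighbourhood $K$ of $[a,y]$ that meets no mirror other than $H$. Then $C=K\cap\{\operatorname{Re}\alpha<0\}$ is a convex subset of $X$ containing $(p,y]$. The section $\langle a,\cdot\rangle$ is defined on each of the two convex halves $C\cap\{\pm\operatorname{Im}\alpha>0\}$. Let $\langle a,\cdot\rangle_\pm$ be its flat extension from that half to all of $C$.

Write $P_H=u^n+c_{n-1}u^{n-1}+\dots+c_0$ and $s=s_H$.

**Lemma 2.** *Let $z\in(p,y]$ be close enough to $p$. Then for $0<j<n$ the segment $[s^{-j}a,z]$ lies in $X$, and $s^{-j}a\in N(a,z)$. Moreover,*
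$$\langle a,z\rangle_++c_0\langle a,z\rangle_-=-\sum_{j=1}^{n-1}c_j\,\langle s^{-j}a,z\rangle. \tag{3}$$

In the setting of [MP], formula (3) reads $\langle a,z\rangle_+-q\langle a,z\rangle_-=(q-1)\langle sa,z\rangle$.

*Proof.* Take $z$ in an open ball centred at $p$ and contained in $K$. The circle $r_\theta z$ stays in this ball. We have $\alpha(z)<0$ and $\alpha(r_\theta z)=e^{i\theta}\alpha(z)$, so $[a,r_\theta z]\subset X$ for $0<\theta<2\pi$. Thus $g(\theta)=\langle a,r_\theta z\rangle$ is flat along this open arc. Extending it flatly to the two ends gives
$$g(0)=\langle a,z\rangle_-,\qquad g(2\pi)=\langle a,z\rangle_+.$$

Each arc $2\pi j/n\le\theta\le2\pi(j+1)/n$ projects to the loop $\tau_z$. Hence $g(2\pi j/n)=g(0)\,\tau_z^{\,j}$ in $L_z$ for $0\le j\le n$. For $0<j<n$ this element is $\langle a,s^jz\rangle=\langle s^{-j}a,z\rangle$. So (3) is the relation $g(0)P_H(\tau_z)=0$ from (2).

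Finally, $s^jz-a$ and $z-a$ have the same orthogonal projection to $H$, while for $0<j<n$
$$|\alpha(s^jz-a)|=|e^{2\pi ij/n}\alpha(z)-1|<|\alpha(z)|+1=|\alpha(z-a)|.$$
Therefore $|z-s^{-j}a|=|s^jz-a|<|z-a|$. $\square$

### The induction

**Proposition 3.** *For every $J\subset O$ there is a subsystem $M^J$ of $L$ over $U_J\cap X$ whose fibre at each generic point $y\in U_J$ is $\sum_{b\in J}R\,\langle b,y\rangle$.*

Whenever these subsystems exist, they have the following two properties, as one sees by moving $z$ to a nearby generic point.

(a) If $z\in U_J\cap X$, $b\in J$ and $[b,z]\subset X$, then $\langle b,z\rangle\in M^J_z$.

(b) If $I\subset J$ and $z\in U_I\cap U_J\cap X$, then $M^I_z\subset M^J_z$.

*Proof.* We use induction on $|J|$, starting from $M^\varnothing=0$. It suffices to show that the stated spans are preserved by transport along paths in $U_J\cap X$ with generic endpoints. The fibres at the other points are then defined by transport.

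*Step 1: reduction to one wall.* Two distinct walls meet in real codimension 2. After a small homotopy in the open set $U_J\cap X$, we may therefore assume that the path is polygonal, has generic vertices, and meets only one wall at a time. Away from the walls all the sections $\langle b,\cdot\rangle$ are flat. So it is enough to consider a crossing at a point $y\in U_J\cap X$ that lies on exactly one wall $\Pi$.

This wall cuts a small ball about $y$ into two halves consisting of generic points. For $b\in O$, let $b',b''\in L_y$ be the transports of $\langle b,\cdot\rangle$ from the two halves, within the ball. Put
$$S'=\sum_{b\in J}Rb',\qquad S''=\sum_{b\in J}Rb''.$$
We must show that $S'=S''$. By symmetry, it suffices to show that $a''\in S'$ for each $a\in J$.

If $[a,y]\subset X$, then $a''=a'$ and we are done. Otherwise $[a,y]$ meets a mirror $H$ at a point $p$, and $\Pi=H+\mathbb Ra$ by (1). A real hyperplane contains at most one complex hyperplane, so $[a,y]$ meets no other mirror. We are thus in the situation of Lemma 2, and $a',a''$ are the elements $\langle a,y\rangle_\pm$ in some order. Consider the flat section
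$$\delta(z)=\langle a,z\rangle_++c_0\langle a,z\rangle_-,\qquad z\in(p,y].$$
Since $a'\in S'$ and $c_0$ is a unit, it suffices to prove that $\delta(y)\in S'$.

*Step 2: from $p$ to $y$.* For $z\in(p,y]$ write $N(z)=N(a,z)$. By Lemma 1, these sets increase as $z$ moves towards $y$, they are contained in $J\setminus\{a\}$, and $z\in U_{N(z)}$. By the induction hypothesis, $M^{N(z)}$ exists and is defined near $z$. We show that
$$\delta(z)\in M^{N(z)}_z \tag{4}$$
holds at $z=y$.

By Lemma 2 and (a), it holds at some point $z_0$ close to $p$. Each condition $b\in N(z)$ is open in $z$ and persists as $z$ moves towards $y$. So there is a subdivision $z_0,z_1,\dots,z_m=y$ of $[z_0,y]$ such that $N(z)=N(z_i)$ for $z\in(z_{i-1},z_i]$.

Suppose that (4) holds at $z_{i-1}$. For $z$ slightly beyond $z_{i-1}$, the segment $[z_{i-1},z]$ still lies in the open set $U_{N(z_{i-1})}\cap X$. Flatness of $\delta$ and (b) give
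$$\delta(z)\in M_z^{N(z_{i-1})}\subset M_z^{N(z_i)}.$$
The segment $[z,z_i]$ lies in $U_{N(z_i)}\cap X$ by Lemma 1(i), so flatness gives (4) at $z_i$. Hence (4) holds at $z_m=y$.

Computing $M^{N(y)}_y$ from a nearby generic point in the first half of the ball, we obtain
$$\delta(y)\in M_y^{N(y)}=\sum_{b\in N(y)}Rb'\subset S'.\qquad\square$$

### The $T_w$ span $\mathcal H$

Take $J=O$ in Proposition 3. Then $M^O$ is a subsystem over all of $X$. By (a), it contains the constant path $\langle a,a\rangle$ at every $a\in O$.

Every path in $X/W$ from $\bar x$ to $\bar y$ lifts to a path from some $a\in O$ to $y$. Its class is the transport of $\langle a,a\rangle$ along this lift, so it lies in $M^O_y$. Thus, for generic $y$,
$$L_y=M_y^O=\sum_{w\in W}R\,\langle w^{-1}x,y\rangle. \tag{5}$$
Transport along $[y,x]$ is an isomorphism $L_y\to\mathcal H$. It sends $\langle w^{-1}x,y\rangle$ to the class of the broken line $w^{-1}x\to y\to x$, which is $T_w$. So the $T_w$ span $\mathcal H$.

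## 3. Linear independence

This section follows [BMR, §4]. The construction of $\mathcal H$ commutes with change of the ring $R$. We may therefore assume that the coefficients $c_{H,j}$ $(0\le j<n_H)$ of the $P_H$ are independent variables, one set for each orbit of mirrors, and that $R=\mathbb Z[c_{H,j},c_{H,0}^{-1}]$.

Let $\varepsilon_{H,j}$ be the primitive idempotent of $\mathbb C\langle s_H\rangle$ on which $s_H$ acts by $e^{2\pi ij/n_H}$. Let $\alpha_H$ be a linear form with kernel $H$. For complex numbers $k=(k_{H,j})$ with $k_{wH,j}=k_{H,j}$, put
$$A_H=\sum_jk_{H,j}\,\varepsilon_{H,j},\qquad\omega=\sum_HA_H\,d\log\alpha_H.$$
Then $\omega$ is a closed $\mathbb CW$-valued form on $X$. Since $A_{wH}=wA_Hw^{-1}$, we have $w^*\omega=w\omega w^{-1}$.

**Integrability.** This is Kohno's criterion. For each intersection $Z$ of two distinct mirrors, let $\omega_Z$ be the part of the sum defining $\omega$ with $H\supset Z$. Then $\omega\wedge\omega=\sum_Z\omega_Z\wedge\omega_Z$.

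The element $A_Z=\sum_{H\supset Z}A_H$ commutes with each $A_H$ for $H\supset Z$, because $s_H$ permutes the mirrors containing $Z$. Fix one such mirror $H_0$ and write
$$\omega_Z=A_Z\,d\log\alpha_{H_0}+\sum_{H\supset Z}A_H\,d\log(\alpha_H/\alpha_{H_0}).$$
The ratios $\alpha_H/\alpha_{H_0}$ are functions on the projective line $\mathbb P(V/Z)$, so their differentials have zero wedge products. Hence $\omega_Z\wedge\omega_Z=0$, and the equation $dF=F\omega$ is integrable.

**Monodromy.** For a path $\gamma$ in $X$, put $\Phi(\gamma)=F(\gamma(0))^{-1}F(\gamma(1))$, where $F$ is any invertible solution continued along $\gamma$. Then $\Phi$ is homotopy invariant and multiplicative, and $\Phi(w\gamma)=w\Phi(\gamma)w^{-1}$.

If $\beta\in B$ lifts to a path $\gamma$ from $x$ to $wx$, put $\rho_k(\beta)=\Phi(\gamma)\,w$. This defines a homomorphism $\rho_k:B\to(\mathbb CW)^\times$. It depends continuously on $k$, and $\rho_0(T_w)=w$.

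**The Hecke relations.** Let $\sigma$ be a braided reflection defined by $H$ and $z$. Write $A=A_H$, $s=s_H$, $n=n_H$ and $\zeta=e^{2\pi i/n}$. Then $\rho_k(\sigma)$ is conjugate to $\Phi(\tilde\tau)s$, where $\tilde\tau$ is the arc $r_\theta z$ from $z$ to $sz$.

Let $p$ be the orthogonal projection of $z$ to $H$. On the disc $p+t(z-p)$, $|t|\le1$, we have $\omega=(A/t+E(t))\,dt$ with $E$ holomorphic. For small $k$, the operators $m+\operatorname{ad}A$ are invertible for all integers $m\ge1$. Under this condition, the Frobenius method [CL, Chapter 4] gives a unique solution of the form $F=t^AG(t)$ with $G$ holomorphic on the disc and $G(0)=1$. This solution is invertible.

The reflection $s$ commutes with $A$ and acts on the disc by $t\mapsto\zeta t$. Uniqueness therefore gives $G(\zeta t)=sG(t)s^{-1}$, and so
$$\Phi(\tilde\tau)\,s=G(1)^{-1}\,e^{2\pi iA/n}\,s\,G(1).$$
It follows that $\rho_k(\sigma)$ is annihilated by the polynomial
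$$P_{H,k}(u)=\prod_{j=0}^{n-1}\big(u-e^{2\pi i(j+k_{H,j})/n}\big).$$
Let $\varphi_k:R\to\mathbb C$ be the specialisation that takes each $P_H$ to $P_{H,k}$. For small $k$, the maps $\varphi_k$ and $\rho_k$ together define a ring homomorphism $\mathcal H\to\mathbb CW$.

**Conclusion.** Suppose that $\sum_wf_wT_w=0$ with $f_w\in R$. The elements $\rho_k(T_w)$ are linearly independent at $k=0$, hence for all small $k$. So $\varphi_k(f_w)=0$ for all small $k$.

The polynomials $P_{H,0}=u^{n_H}-1$ have simple roots. As $k$ ranges over a neighbourhood of $0$, the coefficients of the $P_{H,k}$ therefore fill an open set in the space of all coefficients. Each Laurent polynomial $f_w$ vanishes on this open set, so $f_w=0$. This completes the proof of the Theorem. $\blacksquare$

## 4. Parabolic subalgebras

Marin and Pfeiffer also prove that $\mathcal H$ is free over certain parabolic subalgebras. The straight-line basis gives this for all of them. The general statement is the parabolic freeness conjecture of Malle and Rouquier; see [CC] and [CCPP, §2.3] for previously known cases.

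Let $W'$ be a parabolic subgroup of $W$, that is, the stabiliser of a point $p\in V$. By [St] it is a reflection group, and its mirrors are the mirrors of $W$ through $p$. Let $D$ be an open ball about $p$ that meets only these mirrors, and take $x\in D\cap X$.

Shrinking towards $p$ identifies the braid group $B'$ of $W'$ with $\pi_1((D\cap X)/W')$. The resulting map $B'\to B$ takes braided reflections to braided reflections. It therefore induces a map $\mathcal H'\to\mathcal H$, where $\mathcal H'$ is the Hecke algebra of $W'$ for the same polynomials. Since $D\cap X$ is connected, this map is independent of $x$ up to isomorphism.

**Corollary.** *$\mathcal H$ is free of rank $[W:W']$ as a left $\mathcal H'$-module and as a right $\mathcal H'$-module.*

*Proof.* Choose $y_0$ outside the finitely many proper real subspaces $H+\mathbb R\,wp$. Then the segments $[p,wy_0]$, $w\in W$, meet only mirrors through $p$. The same is true of their convex $\epsilon$-neighbourhoods $K_w$, for some $\epsilon>0$ smaller than the radius of $D$. Take $x$ within $\epsilon$ of $p$, and then a generic $y$ within $\epsilon$ of $y_0$.

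By (5) and (2), the elements $S_w=\langle x,wy\rangle$ span $L_y$. For $v\in W'$ we have $S_{vw}=\langle v^{-1}x,wy\rangle=\beta S_w$, where $\beta\in B$ is the image of the broken line $v^{-1}x\to wy\to x$.

This broken line lies in $K_w\cap X$, and its endpoints lie in $D\cap X$. Homotheties with centre $p$ and ratio in $(0,1]$ preserve both sets. So the broken line is homotopic in $X$, with fixed endpoints, to a path in $D\cap X$. Thus $\beta$ comes from $B'$.

It follows that the left $\mathcal H'$-module $L_y\cong\mathcal H$ is generated by $[W:W']$ elements. By the Theorem, applied to $W$ and $W'$, the resulting surjection $(\mathcal H')^{[W:W']}\to\mathcal H$ is a map between free $R$-modules of the same finite rank. Hence it is an isomorphism.

The statement for right modules follows by applying $\beta\mapsto\beta^{-1}$ to $B$ and $B'$. This exchanges left and right, and replaces each $P_H(u)$ by $P_H(0)^{-1}u^{n_H}P_H(u^{-1})$. $\square$
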